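\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ZZ}{\mathcal{Z}}

\begin{document}
\title{Points in $\RR^3$ and distinct triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $N$ points in $\RR^3$, not all on a line, span at least $c_\eps N^{2-\eps}$ pairwise non-congruent triangles. The exponent $2$ is optimal. The theorem contains the bound $N^{2/3-\eps}$ for distinct distances in $\RR^3$, and the proof does not use that bound. The main ingredient is an estimate for the number of isometries that carry a large part of a finite set back into the set, which we prove by low degree polynomial partitioning and induction.
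\end{abstract}

\section{Introduction}

This paper determines the exponent in the distinct triangles problem in three dimensions. The problem is the three-point version of the Erd\H{o}s distinct distances problem. It belongs to a family of questions about congruent patterns that goes back to Erd\H{o}s and Purdy; see \cite[Chapter 6]{BMP}.

\begin{defn}[Distinct triangles]
A \emph{triangle} is a set of three non-collinear points. For a finite set $P\subset\RR^d$, let $t(P)$ be the number of congruence classes of triangles contained in $P$.
\end{defn}

Rudnev \cite{R} solved the planar problem, using the incidence theorem of Guth and Katz \cite{GK}.

\begin{thm}[Rudnev]\label{rudnev}
If $P\subset\RR^2$ has $N$ points, at most half of which lie on any line, then $t(P)\geq cN^2$.
\end{thm}

In space, a set can have far fewer distances than in the plane: a cubical grid of $N$ points has only $O(N^{2/3})$. Our main theorem says that there is no such saving for triangles.

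\begin{thm}\label{main}
For each $\eps>0$ there is $c_\eps>0$ such that every set $P$ of $N$ points in $\RR^3$, not all on a line, satisfies
$$t(P)\geq c_\eps N^{2-\eps}.$$
\end{thm}

The cubical grid and the regular $N$-gon both have $O(N^2)$ distinct triangles, so the exponent is optimal. Larger patterns follow at once, and the same examples show that the exponent is again optimal.

\begin{cor}
For fixed $m\geq3$ and $N\geq m$, such a set $P$ has at least $c_{m,\eps}N^{m-1-\eps}$ congruence classes of $m$-point subsets.
\end{cor}

\begin{proof}
Choose one ordered triangle from each class, and extend it to an ordered $m$-tuple of distinct points in all possible ways. Only two isometries fix a triangle pointwise, so each congruence class of ordered tuples arises at most twice.
\end{proof}

\subsection{Previous work}

Agarwal and Sharir \cite{AS} proved that a given triangle occurs $O(N^{5/3+\eps})$ times among $N$ points in $\RR^3$. This gives $t(P)\geq c_\eps N^{4/3-\eps}$, which is the best general bound we know of in the literature.

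Recently Tidor, Yu and Zakharov \cite{TYZ} proved that $N$ points in $\RR^3$ have $N^{2/3-o(1)}$ distinct distances, and the preprint \cite{O} gives $c_dN^{2/d}$ in every dimension $d\geq3$. For sets with boundedly many points on each line and circle, one gets about $N^{5/3}$ triangles from these results by adding a third vertex to one segment of each length. Conversely, a set with $K$ distances has at most $K^3$ triangles, so Theorem \ref{main} gives $K\geq c_\eps N^{2/3-\eps}$. We use no result from \cite{TYZ} or \cite{O}.

One of the main obstacles in \cite{TYZ} comes from isometries that map $k\gg N^{2/3}$ points of $P$ into $P$. Under non-concentration hypotheses, their number is bounded there by about $N^3k^{-3/2}$, up to logarithms. The authors note that this is too weak to apply directly, and they conjecture an improvement. Theorem \ref{rich} below gives $N^{4+\eps}k^{-3}$.

\subsection{Outline of the proof}

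For a finite set $A\subset\RR^3$, let $\kappa(A)$ be the minimum of $|A\setminus\ell|$ over all lines $\ell$. Given finite sets $P,Q\subset\RR^3$ and an isometry $g$ of either orientation, put
$$A_g=\{x\in P: g(x)\in Q\},\qquad \kappa_g=\kappa(A_g).$$

\begin{thm}\label{rich}
There is an absolute constant $C_0$ such that for each $\eps>0$ and all sets $P,Q\subset\RR^3$ of at most $N$ points,
$$\sum_{g:\ \kappa_g\geq C_0N^{2/3}}\kappa_g^3\leq C_\eps N^{4+\eps}.$$
\end{thm}

We prove this by the scheme that Guth and Zahl \cite{GZ}, building on \cite{G}, used for two-rich points of curves in $\RR^4$. They partition with a polynomial of constant degree and apply induction in the cells. They repair the resulting defect with a companion incidence theorem about varieties that meet in codimension one, whose proof uses degree reduction.

In our setting, partitioning breaks a rich isometry into pieces that are rich for pairs of cells. The defect is that the pieces may fall below the threshold $C_0N^{2/3}$. The companion theorem, Proposition \ref{threshold}, shows that few isometries are lost in this way. It concerns two families of three-dimensional varieties in the group of rigid motions that meet in surfaces. These families come from \cite{BS,TYZ}, and Proposition \ref{threshold} is a form of the weak bound of \cite{TYZ} at $k\approx N^{2/3}$, with no hypothesis on $P$. The idea of counting rich transformations through nearby points is due to Solymosi and Tardos \cite{SoT}.

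To deduce Theorem \ref{main}, we count pairs of congruent triangles in the framework of Elekes and Sharir \cite{ES}. Once a vertex and its image are fixed, such pairs become pairs of intersecting lines in the rotation group $\RR\PP^3$, as in \cite{RS}. We show that the vertex and its image can always be chosen so that these lines are tangent to a polynomial vector field of degree $O(N^{2/3})$. Together with Theorem \ref{rich}, this gives roughly
$$\#\{\text{pairs of congruent triangles}\}\lesssim N^{2/3}\cdot\#\{\text{pairs of congruent segments}\}+N^4 .$$
If there are $K$ equally popular distances, it follows that $t(P)\gtrsim\min(KN^{4/3},N^2)$, up to factors $N^\eps$. Since $t(P)\leq K^3$, this forces $t(P)\gtrsim N^{2-\eps}$. The inequality needs $P$ to be spread out with respect to curves and cones, and we treat the other cases directly.

\section{Notation and background}

\subsection{Notation}

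The expressions $X\lesssim Y$ and $X=O(Y)$ mean $X\leq CY$. Subscripts indicate parameters on which $C$ may depend. A \emph{regulus} is the set of lines in projective space that meet three given pairwise skew lines, so a doubly ruled quadric carries two reguli. A \emph{cone at $p$} is a real plane through $p$ or an irreducible real quadric cone with vertex $p$.

\subsection{Incidence geometry}

The Szemer\'edi--Trotter theorem \cite{ST} states that $m$ points and $n$ lines in the real projective plane have $O(m^{2/3}n^{2/3}+m+n)$ incidences. We also use the following results.

\begin{thm}[Beck \cite{B}]\label{beck}
(a) Any $n$ points in $\RR^2$, at most $3n/4$ of them on any line, span $\gtrsim n^2$ lines.

(b) There are $\beta,\gamma>0$ such that any $n$ points in $\RR^3$ either include $\beta n$ coplanar points or span at least $\gamma n^3$ planes.
\end{thm}

\begin{thm}[Guth and Katz \cite{GK}]\label{gk}
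(a) Among $n\geq2$ points in $\RR^2$ there are $O(n^3\log n)$ quadruples with $|x-y|=|x'-y'|\neq0$.

(b) A set of at most $L$ lines in $\RR^3$, with at most $L^{1/2}$ in any plane or doubly ruled quadric, has $O(L^{3/2})$ intersection points.

(c) Given $L$ lines in $\RR^3$ with at most $s$ in any plane, and $r\geq3$, the number of points on at least $r$ of the lines is $O(L^{3/2}r^{-2}+Lsr^{-3}+Lr^{-1})$.
\end{thm}

\begin{lemma}\label{disjoint}
Consider subsets of a set of size at most $N$, each with at least $k\geq2N^{1/2}$ elements, any two of which share at most one element. There are at most $2N/k$ of them, and their sizes sum to at most $2N$.
\end{lemma}

\begin{proof}
In a subfamily of at most $2N/k+1\leq k/2+1$ sets, each set has at least half of its elements to itself. So the sizes in such a subfamily sum to at most $2N$, and both claims follow.
\end{proof}

\subsection{Ruled surfaces and polynomial partitioning}

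The next statement is classical. It combines the Cayley--Salmon bound for lines on a non-ruled surface with the description of singly ruled surfaces; see \cite[Section 3]{GK} and \cite{K}.

\begin{thm}\label{ruled}
Let $S\subset\CC\PP^3$ be an irreducible surface of degree $D$ that is neither a plane nor a smooth quadric. All but $O(D^2)$ of the lines in $S$ belong to a family $\Gamma_S$ that is either empty or an irreducible curve of degree $D$ in Pl\"ucker space. In particular, every line meets either all members of $\Gamma_S$ or at most $D$ of them.
\end{thm}

Say that a finite set has \emph{type} $(v,E)$ if it lies in a real algebraic subset of $\RR^3$ of dimension at most $v$, defined by polynomials of degree at most $E$.

\begin{lemma}\label{partition}
Let $P$ and $Q$ have at most $N$ points each, and types $(v,E)$ and $(w,E)$, where $1\leq v,w\leq 3$. For each $r\geq1$ there are partitions $P=P_0\cup P_1\cup\cdots$ and $Q=Q_0\cup Q_1\cup\cdots$ into $O(r)$ parts such that:
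\begin{enumerate}
\item $P_0$ and $Q_0$ have types $(v-1,E')$ and $(w-1,E')$, where $E\leq E'=O_{E,r}(1)$;
\item $|P_i|,|Q_j|\leq N/r$ for $i,j\geq1$;
\item for each isometry $g$, there are $O_E(r)$ pairs $i,j\geq1$ with $g(P_i)\cap Q_j\neq\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V\supset P$ and $W\supset Q$ be the algebraic sets. A generic linear map $\pi:\RR^3\to\RR^v$ is injective on $P$ and finite-to-one on $V$. The partitioning theorem of \cite{GK} gives a nonzero polynomial $f$ of degree $O(r^{1/v})$ such that each of the $O(r)$ components of $\RR^v\setminus Z(f)$ contains at most $N/r$ points of $\pi(P)$. These components define the sets $P_i$, and we put $P_0=P\cap Z(f\circ\pi)$. Define $\pi'$, $f'$ and the $Q_j$ in the same way. The first two properties follow.

Let $u=\min(v,w)$. The set $U=V\cap g^{-1}W$ has dimension at most $u$, and $F=(f\circ\pi)(f'\circ\pi'\circ g)$ has degree $O(r^{1/u})$. By the theorem of Barone and Basu \cite{BB}, the set $U\setminus Z(F)$ has $O_E(1+(\deg F)^u)=O_E(r)$ components. Each component accounts for at most one pair $(i,j)$.
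\end{proof}

\subsection{Polynomials on the group of rigid motions}\label{group}

Let $G\subset\RR^{12}$ be the group of orientation-preserving isometries of $\RR^3$. For a pair of points $a=(x,x')$, and for an orientation-reversing isometry $\tau$, put
$$F_a=\{h\in G: h(x)=x'\},\qquad F_\tau=\{\tau\circ\sigma_\pi:\ \pi\text{ a plane}\},$$
where $\sigma_\pi$ is the reflection in $\pi$. We call these sets \emph{flats}.

Identify $\RR^3$ with the pure quaternions. The members of $F_a$ are the maps $h_q(w)=x'+q(w-x)q^{-1}$ with $q$ a nonzero quaternion, and this identifies $F_a$ with $\RR\PP^3$. We parametrize $F_\tau$ by the coordinates $(n,c)$ of the plane $n\cdot w=c$. A polynomial of degree at most $d$ on $G$, restricted to a flat and multiplied by $|q|^{2d}$ or $|n|^{2d}$, is a form of degree $2d$ in four variables.

Conjugation by a pure quaternion $n$ is the half-turn about $n$, which is minus the reflection in $n^\perp$. Suppose that $\tau(x)=x'$, and write the linear part of $\tau$ as $w\mapsto-q_0wq_0^{-1}$. Then $F_a\cap F_\tau$ is the projective plane $q_0\RR^3$. This gives a bijection between the planes in $F_a$ and the orientation-reversing isometries that take $x$ to $x'$.

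An \emph{infinitesimal motion} is a vector field $\xi(w)=\omega\times w+v$. For a polynomial $f$ on $G$, let $\xi f(h)=\frac{d}{ds}f(h\circ e^{s\xi})|_{s=0}$. This is linear in $\xi$ and does not raise the degree of $f$. Clearly
\begin{equation}\label{tangent}
f|_{F_{(x,x')}}=0\ \text{ and }\ \xi(x)=0\quad\Longrightarrow\quad \xi f|_{F_{(x,x')}}=0 .
\end{equation}
The next lemma adapts the minimal polynomial argument for joints \cite{KSS,Q}.

\begin{lemma}\label{vanish}
There is an integer $d=d(N)=O(N^{2/3})$ with the following property. For every nonempty family of at most $N^2$ flats, there are a polynomial $f$ of degree at most $d$ and an infinitesimal motion $\xi$ such that $f$ vanishes on the union of the flats and $\xi f$ does not.
\end{lemma}

\begin{proof}
Since $\dim G=6$, the polynomial functions of degree at most $d$ on $G$ form a space of dimension $\gtrsim d^6$. Each flat imposes $O(d^3)$ linear conditions. So for a suitable $d=O(N^{2/3})$, the subspace $I$ of functions vanishing on all the flats is nonzero. If every $\xi$ preserved $I$, then so would right translation by every element of the connected group $G$. Every function in $I$ would then vanish on all of $G$, a contradiction.
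\end{proof}

\section{Warm-up: isometries at the threshold}

In this section $P$ and $Q$ have at most $N$ points each. Our goal is the following companion theorem.

\begin{prop}\label{threshold}
There is an absolute constant $C_0\geq1$ such that the number of isometries with $\kappa_g\geq C_0N^{2/3}$ is $O(N^2\log 2N)$.
\end{prop}

We distinguish three cases, according to whether $A_g$ concentrates on two lines, on a plane, or on neither.

\begin{lemma}\label{twolines}
Let $k\geq2N^{1/2}$. There are $O(N^4/k^3)$ isometries $g$ for which two distinct lines each contain at least $k$ points of $A_g$.
\end{lemma}

\begin{proof}
By Lemma \ref{disjoint}, there are at most $4N^2/k$ triples $(x,\ell_1,\ell_2)$ in which $\ell_1\neq\ell_2$ each contain at least $k$ points of $P$, and $x\in P\cap\ell_1$. The same holds for $Q$. Each $g$ maps at least $k$ triples for $P$ to triples for $Q$. A triple and its image determine $g$ up to $O(1)$ choices.
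\end{proof}

\begin{lemma}\label{planar}
Let $k\geq CN^{1/2}$, where $C$ is a large absolute constant. There are $O(N^4k^{-3}\log2N)$ isometries $g$ for which $A_g$ has a coplanar subset of at least $k$ points with at most $k/4$ on any line.
\end{lemma}

\begin{proof}
For a plane $\pi$, let $P_\pi$ be obtained from $P\cap\pi$ by deleting a line containing the most points. Thus $|P_\pi|=\kappa(P\cap\pi)$. Define $Q_\pi$ similarly.

We first show, following Elekes and T\'oth \cite{ET}, that for each integer $m\geq k/2$ there are $O(N^2/m^2)$ planes with $|P_\pi|\geq m$. Such a plane contains a set of between $m$ and $2m$ points of $P$, at most three quarters of them on any line. Indeed, if the deleted line has at least $m$ points, take $m$ points on it and $m$ off it; otherwise take any $\min(2m,|P\cap\pi|)$ points. By Theorem \ref{beck}(a), there are $\gtrsim m$ points $x\in P\cap\pi$ that are joined to $P\cap\pi$ by $\gtrsim m$ distinct lines. Apply Lemma \ref{disjoint} to the set of lines joining $x$ to $P$. It shows that each $x$ plays this role for $O(N/m)$ planes, which proves the claim. Summing over dyadic $m$ gives
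$$\sum_{\pi:\ |P_\pi|\geq k/2}|P_\pi|^{3/2}\lesssim N^2k^{-1/2},$$
and likewise for $Q$.

For each $g$ in the lemma there is a plane $\pi$ such that $g$ maps at least $k/2$ points of $P_\pi$ into $Q_{g(\pi)}$. So $g$ gives $\gtrsim k^2$ tuples $(\pi,\pi',x,y,x',y')$ with $x,y\in P_\pi$, $x',y'\in Q_{\pi'}$ and $|x-y|=|x'-y'|\neq0$. Each tuple comes from at most four isometries. By Cauchy--Schwarz and Theorem \ref{gk}(a), a pair $(\pi,\pi')$ occurs in $O(|P_\pi|^{3/2}|Q_{\pi'}|^{3/2}\log2N)$ tuples. There are therefore $O(N^4k^{-1}\log2N)$ tuples, and the lemma follows.
\end{proof}

\begin{lemma}\label{spatial}
Let $k>12d(N)/\gamma$, with $\gamma$ as in Theorem \ref{beck}. There are at most $2N^2$ isometries $g$ for which $A_g$ has a $k$-point subset that spans at least $\gamma k^3$ planes.
\end{lemma}

\begin{proof}
Suppose not. After reflecting $Q$ if necessary, we can select exactly $N^2$ such isometries $\tau$ that reverse orientation. Fix a $k$-point subset for each $\tau$, and call $\tau$ \emph{incident} to the pairs $(x,\tau(x))$ with $x$ in that subset. Write $d=d(N)$.

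Repeatedly delete any pair in $P\times Q$ incident to at most $2d$ remaining isometries, and any isometry that has lost more than $\gamma k/2$ of its pairs. Deleting pairs destroys at most $2dN^2$ incidences, which is less than $N^2\gamma k/2$. So some isometries survive. Apply Lemma \ref{vanish} to their flats $F_\tau$ to obtain $f$ and $\xi$. If a pair $a$ survives, then $f$ vanishes on more than $2d$ planes in $F_a$, and hence on $F_a$.

Let $\tau$ survive. The points $x$ of its surviving pairs span at least $\gamma k^3/2$ planes. Suppose that $\pi$ is spanned by three of these points $x,y,z$. Then $\tau\sigma_\pi$ lies in the three corresponding flats $F_a$. The fields $\omega\times(w-x)$, $\omega\times(w-y)$ and $\omega\times(w-z)$, for $\omega\in\RR^3$, span all infinitesimal motions, because their differences span the translations. By \eqref{tangent}, $\xi f(\tau\sigma_\pi)=0$.

On the other hand, a nonzero form of degree $2d$ on the space of planes vanishes on at most $6dk^2$ of the planes spanned by $k$ points. To see this, view the $k$ points as planes in the dual space, and the spanned planes as vertices of their arrangement. The zero set contains at most $2d$ of the $k$ planes, and these carry at most $2dk^2$ vertices. It contains at most $2d$ lines in each remaining plane, and these lines carry at most $2dk^2$ vertices in total. Every other intersection line of two planes contains at most $2d$ zeros.

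Since $\gamma k^3/2>6dk^2$, the function $\xi f$ vanishes on every surviving $F_\tau$. This contradicts the choice of $f$ and $\xi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{threshold}]
Let $k=\lceil C_0N^{2/3}\rceil$ with $C_0$ large, and suppose that $\kappa_g\geq k$. If two lines each contain at least $\beta k/4$ points of $A_g$, then $g$ is counted by Lemma \ref{twolines}. Otherwise, choose $k$ points of $A_g$ off its richest line. Every line contains fewer than $\beta k/4$ of them. By Theorem \ref{beck}(b), $g$ is counted either by Lemma \ref{planar}, with $\beta k$ in place of $k$, or by Lemma \ref{spatial}.
\end{proof}

\section{Proof of Theorem \ref{rich}}

Let $W_N(P,Q)$ be the sum in Theorem \ref{rich}, with $C_0$ from Proposition \ref{threshold}. Fix $\eps>0$. We prove that if $P$ and $Q$ have types $(v,E)$ and $(w,E)$, then
\begin{equation}\label{indhyp}
W_N(P,Q)\leq C(v,w,E)\,N^{4+\eps}.
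\end{equation}
The theorem is the case $v=w=3$. We use induction on $v+w$, for all $E$ at once, and then induction on $N$. If $v=0$ or $w=0$, then $|A_g|=O_E(1)$, so the sum is empty unless $N=O_E(1)$. Bounded values of $N$ are covered by enlarging the constant, since a triangle and its image determine two isometries.

Let $v,w\geq1$, and apply Lemma \ref{partition} with a large constant $r=r(E,\eps)$. The products
$$P_0\times Q,\qquad (P\setminus P_0)\times Q_0,\qquad P_i\times Q_j\quad(i,j\geq1)$$
partition $P\times Q$. Sorting the points $x\in A_g$ by the product containing $(x,g(x))$ divides $A_g$ into at most $m$ nonempty \emph{pieces}, where $m=O_E(r)$ does not depend on $g$.

We first discard two kinds of isometries from the sum. By Proposition \ref{threshold}, those with $\kappa_g<4mC_0N^{2/3}$ contribute $O_m(N^4\log2N)$. Among the others, discard those for which two distinct lines each contain at least $\kappa_g/(2m)$ points of $A_g$. By Lemma \ref{twolines}, each dyadic range of $\kappa_g$ contributes $O_m(N^4)$, so these also contribute $O_m(N^4\log2N)$.

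Let $g$ be one of the remaining isometries, and remove a richest line from each piece of $A_g$. At most one line in space contains $\kappa_g/(2m)$ or more points of $A_g$, and at least $\kappa_g$ points lie off it. The other removed lines account for at most $\kappa_g/2$ points. Hence $\sum\kappa(A)\geq\kappa_g/2$, where $A$ runs over the pieces.

The pieces with $\kappa(A)<C_0N^{2/3}$ contribute at most $\kappa_g/4$ to this sum, so the others contribute at least $\kappa_g/4$. Apply H\"older's inequality to the latter pieces and sum over $g$. With $N'=\lfloor N/r\rfloor$, we obtain
$$W_N(P,Q)\lesssim m^2\sum_{i,j\geq1}W_{N'}(P_i,Q_j)+W_N(P_0,Q)+W_N(P\setminus P_0,Q_0)+O_m(N^4\log2N).$$
The two middle terms are $O_{E,r,\eps}(N^{4+\eps})$, by induction on $v+w$. By induction on $N$, the first term is
$$O_E\big(r^2\cdot r^2\cdot C(v,w,E)(N/r)^{4+\eps}\big)=O_E(r^{-\eps})\,C(v,w,E)N^{4+\eps}.$$
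Choose $r$ so that this term contributes at most half of the right side of \eqref{indhyp}. Then choose $C(v,w,E)$ large enough to absorb the other terms and the case $N<r$. This proves \eqref{indhyp}. \qed

\section{Incidence bounds coming from vector fields}

Let $H$ be a graph on a point set $P$. Let $\mathcal E(H)$ count the tuples $(x,y,x',y')$ in which $xy$ and $x'y'$ are edges of equal length. Let $\mathcal T(H)$ count the tuples $(x,y,z,x',y',z')$ in which $xyz$ and $x'y'z'$ are non-collinear, all six sides are edges, and corresponding sides have equal lengths.

\begin{prop}\label{energy}
Let $\eps>0$, and let $P\subset\RR^3$ have $N$ points, at most $2N^{2/3}$ on any line. Suppose that for each $p\in P$, every line through $p$ contains at most $N^\eps$ neighbors of $p$ in $H$, and every cone at $p$ contains at most $N^{2/3+\eps}$ neighbors of $p$. Then
$$\mathcal T(H)\lesssim_\eps N^{2/3+4\eps}\mathcal E(H)+N^{4+4\eps}.$$
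\end{prop}

We deduce this from a statement about lines. For a finite set $\LL$ of lines in $\RR^3$, let $I(\LL)$ be the number of unordered pairs of distinct lines that meet. If $X$ is a point or a plane, let $\LL_X$ be the set of lines through or in $X$. Given $B\geq1$, call $X$ \emph{heavy} if $|\LL_X|>B$ and \emph{light} otherwise, and put
$$h_B(\LL)=\sum_{X\text{ heavy}}|\LL_X|^2.$$
A line is \emph{tangent} to a vector field if the field is parallel to the line, or zero, at each of its points.

\begin{lemma}\label{field}
Let $\LL$ be a set of $L\geq1$ lines in $\RR^3$, at most $B$ in any regulus, all tangent to a nonzero polynomial vector field of degree at most $B$. Then
$$I(\LL)\lesssim(\log2L)^2\big(LB+h_B(\LL)\big).$$
\end{lemma}

\begin{proof}[Proof of Proposition \ref{energy} using Lemma \ref{field}]
We may assume that $N$ is large. Put $B=2N^{2/3+\eps}$ and $Q=P$. Form a graph on $P\times P$ by joining $(x,x')$ to $(y,y')$ when $xy$ and $x'y'$ are edges of $H$ of equal length. The tuples counted by $\mathcal T(H)$ are $3$-cycles in this graph. We delete the vertices one at a time, and count each tuple when its first vertex is deleted.

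Apply Lemma \ref{vanish} to the flats of the remaining vertices. The next vertex to be deleted is a pair $a=(x,x')$ for which $\xi f$ does not vanish identically on $F_a$.

For pure quaternions $u,u'$ with $|u|=|u'|\neq0$, let $\ell(u,u')=\{q: qu=u'q\}$. This set has the form $q_1\operatorname{span}(1,u)$, so it is a line in $F_a=\RR\PP^3$. Every line arises in this way, and it determines $(u,u')$ up to a common scalar. The lines $\ell(u,u')$ and $\ell(v,v')$ meet exactly when a rotation takes $u,v$ to $u',v'$, that is, when
\begin{equation}\label{meet}
u\cdot v=u'\cdot v'.
\end{equation}
Each remaining neighbor $b=(y,y')$ of $a$ gives the line $F_a\cap F_b=\ell(y-x,y'-x')$. Let $\LL$ be the set of these lines. Each comes from at most $N^\eps$ neighbors, since the line determines the line $xy$, and then $y$ determines $y'$. A non-collinear triple gives two distinct lines that meet. So the number of tuples counted at $a$ is $O(N^{2\eps}I(\LL))$. We now check the hypotheses of Lemma \ref{field}.

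\emph{The vector field.} Write $d=d(N)$. For $v\in\RR^3$ let $\xi_v$ be the constant field $v$, and define a pure quaternion $\phi(q)$ by $\phi(q)\cdot v=|q|^{2d}\,\xi_vf(h_q)$. The coordinates of $\phi$ are forms of degree $2d$. Every infinitesimal motion is the sum of a constant field and a field vanishing at $x$. So $\phi\not\equiv0$, by \eqref{tangent} and the choice of $a$.

If $h_q\in F_a\cap F_b$, apply \eqref{tangent} to $\omega\times(w-x)$ and to $\omega\times(w-y)$ and subtract. This gives $\phi(q)\cdot(\omega\times(y-x))=0$ for all $\omega$, so $\phi(q)$ is parallel to $y-x$. Therefore the map $\Psi(q)=q\phi(q)$ sends the subspace $\ell(y-x,y'-x')$ into itself. Choose a generic linear functional $\lambda$, and work in the chart $\lambda=1$, which contains all the intersection points of $\LL$. The field $\Psi(q)-\lambda(\Psi(q))q$ on this chart has degree at most $2d+2\leq B$, and all lines of $\LL$ are tangent to it. It is nonzero because $\Psi\not\equiv0$ and $\Psi(q)\perp q$.

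\emph{Reguli.} Consider the form $|u|^2-|u'|^2$ on $\RR^3\oplus\RR^3$. By \eqref{meet}, three pairwise skew lines give three pairwise non-orthogonal null vectors, and their Gram determinant is nonzero. A regulus therefore consists of the null directions in a three-dimensional subspace $U$ on which the form is nondegenerate.

One of the two projections $U\to\RR^3$, say the first, has rank at least two. If the rank is three, the vectors $u$ of the regulus lie on an irreducible quadric cone. If it is two, they lie in a plane. In both cases, each direction of $u$ comes from at most two null directions of $U$. So the regulus contains at most $2N^{2/3+\eps}=B$ lines of $\LL$.

\emph{Heavy points and planes.} A point of $F_a$ on $k$ lines of $\LL$ is an isometry $g$ with $g(x)=x'$ and $|A_g|\geq k$. Now suppose that the plane $q_0\RR^3$ contains $\ell(u,u')$. Then infinitely many half-turns take $u$ to $q_0^{-1}u'q_0$, which forces $u'=-q_0uq_0^{-1}$. So a plane containing $k$ lines of $\LL$ corresponds, as in Section \ref{group}, to an orientation-reversing $g$ with $g(x)=x'$ and $|A_g|\geq k$.

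Sum over all deleted vertices. The numbers $|\LL|$ sum to at most $\mathcal E(H)$, and the numbers $h_B(\LL)$ sum to at most $\sum_{|A_g|>B}|A_g|^3$. If $|A_g|>B$, then $\kappa_g\geq|A_g|-2N^{2/3}\geq|A_g|/2\geq C_0N^{2/3}$. So the last sum is $O_\eps(N^{4+\eps})$ by Theorem \ref{rich}. Lemma \ref{field} now gives the proposition.
\end{proof}

To prove Lemma \ref{field}, we need a version of Theorem \ref{gk} that allows heavy points and planes.

\begin{lemma}\label{gkheavy}
If $\LL$ is a set of $L\geq1$ lines in $\RR^3$, at most $B$ in any regulus, then
$$I(\LL)\lesssim(\log2L)^2\big(L^{3/2}+LB+h_B(\LL)\big).$$
\end{lemma}

\begin{proof}
Put $Y=L^{3/2}+LB+h_B(\LL)$. Repeatedly choose a plane or doubly ruled quadric $S_i$ that contains the largest number $n_i$ of remaining lines, and remove those lines. Stop when this number is at most $L^{1/2}$. There are at most $L^{1/2}$ steps, and $\sum n_i^2\lesssim Y$.

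An intersection point lies on two lines removed at the same step, or on some $S_i$ and a line not contained in it, or on two lines that were never removed. By Theorem \ref{gk}(b), there are $O(Y)$ intersection points.

Divide $\LL$ into $J=O(\log2L)$ classes $\LL_j$. One class consists of the lines never removed, and for it we set $s_j=L^{1/2}$. Each other class consists of the lines removed at steps with $s_j/2<n_i\leq s_j$, where $s_j$ is a power of two. No plane contains more than $s_j$ lines of $\LL_j$, and $\sum_j|\LL_j|s_j\lesssim Y$. Let $r_j(q)$ be the number of lines of $\LL_j$ through $q$. Theorem \ref{gk}(c), summed over dyadic ranges, gives
$$\sum_j\ \sum_{q:\ 3\leq r_j(q)\leq B}r_j(q)^2\lesssim Y\log2L.$$
The number of pairs meeting at a light point $q$ is at most $4J^2+J\sum_{j:\,r_j(q)\geq3}r_j(q)^2$. The heavy points contribute at most $h_B(\LL)$. Adding these bounds proves the lemma.
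\end{proof}

\begin{proof}[Proof of Lemma \ref{field}]
Write the field as $f\psi$, where $f$ is a polynomial and the coordinates of $\psi$ have no common factor. Every line of $\LL$ not contained in $Z(f)$ is tangent to $\psi$.

We claim that there is a surface $Z\supset Z(f)$ of degree $O(B)$ such that $\psi$ has at most two zeros on each line of $\LL$ not contained in $Z$. The vector $\psi\times(D\psi\,\psi)$ vanishes on every line tangent to $\psi$. If it has a coordinate $w\not\equiv0$, then $Z=Z(fw)$ contains all the lines, and the claim holds.

Otherwise we use the classical fact that a line in a congruence has at most two focal points. Assume that $\psi_1\not\equiv0$, and put $Z=Z(f\psi_1)$ and $u=\psi/\psi_1$. The vector $Du\,u$ is parallel to $u$ and has first coordinate zero, so it vanishes. Let $\ell\in\LL$ with $\ell\not\subset Z$, and choose $y^0\in\ell\setminus Z$. For complex $y$ near $y^0$ with $y_1=y^0_1$, put $\Phi(y,s)=y+su(y)$. Then $u(\Phi(y,s))=u(y)$ for small $s$, and therefore
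\begin{equation}\label{straight}
\psi(\Phi(y,s))=\psi_1(\Phi(y,s))\,u(y)\qquad\text{for all }s\in\CC.
\end{equation}
The Jacobian of $\Phi$ at $(y^0,s)$ is a polynomial in $s$ of degree at most two, and it is nonzero at $s=0$. If $s$ is not a root, then the image of $\Phi$ contains a complex neighborhood of the point $\Phi(y^0,s)$ of $\ell$. Were $\psi$ to vanish at that point, \eqref{straight} would show that $\psi$ vanishes on a nonempty open piece of the complex surface $\psi_1=0$. Its coordinates would then have a common factor. This proves the claim.

We need only count pairs that meet at light points. Let $\LL'$ be the set of lines contained in $Z$. First consider pairs that include a line outside $\LL'$. At most $2LB$ of them meet at zeros of $\psi$. At any other point, at most one line lies outside $\LL'$, because $\psi$ determines its direction. If $r\geq1$ lines of $\LL'$ also pass through the point, we get $r\leq1+\binom r2$ pairs. There are $O(LB)$ such points, since each is an intersection of $Z$ with a line not contained in $Z$. So these pairs number at most $O(LB)+I(\LL')$, and it suffices to bound $I(\LL')$.

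Decompose $Z$ into complex irreducible components. Let $\LL''$ be the set of lines of $\LL'$ that belong to one of the families $\Gamma_S$ of Theorem \ref{ruled}, and assign each such line to one family. Consider intersecting pairs $(\ell,\ell'')$ in which $\ell''$ is assigned to $\Gamma_S$. Those in which $\ell$ does not meet all members of $\Gamma_S$ number $O(LB)$ in total.

If at most two lines meet all members of $\Gamma_S$, then each $\ell''$ is in at most two further pairs. Suppose instead that three lines do so. They are not pairwise skew, since $S$ is not a smooth quadric, so two of them meet at a point $o$. Every member of $\Gamma_S$ then passes through $o$ or lies in the plane of those two lines. As $\Gamma_S$ is irreducible and $S$ is not a plane, all its members pass through $o$, and so does every line that meets them all. The further pairs thus meet at $o$, and if $o$ is light, each $\ell''$ is in at most $B$ of them. Hence $O(LB)$ pairs at light points involve $\LL''$.

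It remains to treat $\LL_0=\LL'\setminus\LL''$. Let $\Pi$ be the set of heavy planes among the components of $Z$. The exceptional lines of Theorem \ref{ruled}, the smooth quadrics and the light planes account for $O(B^2)$ lines. Therefore $|\LL_0|\lesssim B^2+\sum_{X\in\Pi}|\LL_X|$. Since $|\Pi|=O(B)$, H\"older's inequality gives
$$|\LL_0|^{3/2}\lesssim LB+B^{1/2}\sum_{X\in\Pi}|\LL_X|^{3/2}\leq LB+h_B(\LL).$$
Applying Lemma \ref{gkheavy} to $\LL_0$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}

In this section, a \emph{curve} is an irreducible complex algebraic curve of degree at most four.

\subsection{Dealing with rich curves}

The classification in the next proof follows the rigidity argument of Charalambides \cite{C}.

\begin{lemma}\label{curves}
Suppose that $P$ is not collinear, and that $n\geq1$ distinct curves each contain at least $S\geq n^2$ points of $P$. Then $t(P)\gtrsim n^2S^2$.
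\end{lemma}

\begin{proof}
We may assume that $S$ is a large integer. Then each curve is defined over $\RR$ and contains a smooth real arc. Select $S$ points of $P$ on each curve.

A single curve $\gamma$ gives $\gtrsim S^2$ triangles. Indeed, fix $z\in P$, off $\gamma$ if $\gamma$ is a line and on $\gamma$ otherwise. Each sphere centered at $z$, and each line through $z$, meets $\gamma$ in $O(1)$ points. So we may assume that $n$ is large.

For three of the curves, not necessarily distinct, let $\Delta:\gamma_1\times\gamma_2\times\gamma_3\to\CC^3$ record the three squared distances. Suppose that $\Delta$ is dominant. The triples that are collinear, singular, or critical for $\Delta$ lie in a proper subvariety of bounded degree, which contains $O(S^2)$ of the $S^3$ selected triples. The others are isolated in their fibers, so each fiber contains $O(1)$ of them. Then $t(P)\gtrsim S^3\geq n^2S^2$. We may therefore assume that the Jacobian of $\Delta$ vanishes identically for every triple of curves.

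\emph{Each curve is a line or a circle.} On an arc of $\gamma$ with unit tangent $T$, put $h(x,y)=(x-y)\cdot T(x)$. The Jacobian condition for $(\gamma,\gamma,\gamma)$ is
$$h(x,y)h(y,z)h(z,x)+h(y,x)h(z,y)h(x,z)=0.$$
Fix $z$. On a short arc near $z$, the field $v(x)=T(x)h(z,x)/h(x,z)$ is defined and nonzero, and it satisfies $(x-y)\cdot(v(x)-v(y))=0$. Fix $x_0$ on this arc and put $w(x)=v(x)-v(x_0)$. Then
$$(x-x_0)\cdot w(y)+(y-x_0)\cdot w(x)=0.$$
The values of $w$ lie in the span of the vectors $x-x_0$, so $w(y)$ is a skew-symmetric linear function of $y-x_0$. Thus $v$ is the restriction of an infinitesimal motion, and the arc lies on a line, a circle or a helix. A helix is not algebraic.

\emph{The curves are parallel lines or coaxial circles, with at most one exception.} Suppose first that all are lines, and consider $(\gamma,\gamma,\gamma')$. The triangles with a fixed vertex $z\in\gamma'\setminus\gamma$ form a two-dimensional family of classes, and each class determines the distance from $z$ to $\gamma$. This distance must therefore be constant, so the lines are parallel.

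Now suppose that $\gamma$ is a circle of radius $\rho$. Use cylindrical coordinates $(r,\theta,\zeta)$ in which $\gamma$ is $r=\rho$, $\zeta=0$. Along an arc of $\gamma'$, put $A=\rho^2+r^2+\zeta^2$ and $R=2\rho r$. If $\gamma'$ is not the axis, the squared distances for $(\gamma,\gamma,\gamma')$ are
$$2\rho^2(1-\cos(\alpha-\alpha')),\qquad A-R\cos\alpha,\qquad A-R\cos\alpha',$$
where $\alpha,\alpha'$ are the angles of the first two vertices relative to the third. Their Jacobian is a constant multiple of
$$R\sin(\alpha-\alpha')\big[\dot A(\sin\alpha-\sin\alpha')-\dot R\sin(\alpha-\alpha')\big].$$
So $A$ and $R$ are constant, and $\gamma'$ is a circle coaxial with $\gamma$. We discard the axis if it is one of our curves.

\emph{Counting.} For three distinct curves, the image of $\Delta$ lies in an explicit irreducible surface $\Sigma$, with coordinates $D_1,D_2,D_3$. For parallel lines at mutual squared distances $a_1,a_2,a_3$, it is the cone
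$$X_1^2+X_2^2+X_3^2=2(X_1X_2+X_2X_3+X_3X_1),\qquad X_i=D_i-a_i.$$
Its vertex determines the $a_i$. There are $\gtrsim n^2$ different triples $(a_1,a_2,a_3)$. This follows from Theorem \ref{rudnev}, applied to a cross-section, unless more than half of the cross-section is collinear. In that case it follows by fixing an extreme point on the line.

For coaxial circles, the squared distance between two of them has the form $A_i-R_i\cos\alpha_i$ with $R_i>0$, and $\Sigma$ is the Cayley cubic
$$X_1^2+X_2^2+X_3^2-2X_1X_2X_3=1,\qquad X_i=(A_i-D_i)/R_i.$$
Its four singular points, at which all $X_i=\pm1$, determine the $A_i$ and $R_i$. With the first circle fixed, these determine each other circle up to two choices. So again there are $\gtrsim n^2$ different surfaces.

For each surface, take a triple of curves that produces it, and fix a selected point on the first curve. Varying the other two vertices gives a set of $\gtrsim S^2$ points of $\Sigma$ that come from non-collinear triples. This set projects $O(1)$-to-one into an $S\times S$ grid. Any other surface meets $\Sigma$ in an algebraic set of dimension at most one and bounded degree, so it contains $O(S)$ of these points. Take $\lfloor cn^2\rfloor\leq cS$ of the surfaces, with $c$ a small constant. By inclusion-exclusion they give $\gtrsim n^2S^2$ distinct points.
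\end{proof}

\subsection{Dealing with rich cones}

Fix $0<\eps<1/10$. In this subsection $P$ has $N\to\infty$ points, and we assume that
\begin{equation}\label{spread}
\text{every curve contains at most }2N^{2/3}\text{ points of }P,\text{ and every plane at most }N^{1-\eps}.
\end{equation}
Put $B=N^{2/3+\eps}$ and $D=N/B$.

\begin{lemma}\label{cones}
For each $p\in P$, let $\ZZ_p$ be a set of at most $D$ cones at $p$, each containing at least $B$ points of $P$. Then the number of pairs $(p,x)\in P^2$ with $x$ on a member of $\ZZ_p$ is $o(N^2)$.
\end{lemma}

\begin{proof}
Suppose that for arbitrarily large $N$ there are at least $\eta N^2$ such pairs. Implied constants may depend on $\eta$. For each pair, choose $C(p,x)\in\ZZ_p$ containing $x$.

\emph{Step 1. There are curves $\gamma(x)\ni x$ such that $\gamma(x)\subset C(p,x)$ for $\gtrsim N^2$ of the pairs.} By H\"older's inequality, there are $\gtrsim N^4$ tuples $(p_1,p_2,p,x)$ such that $(p_1,x)$, $(p_2,x)$ and $(p,x)$ are among our pairs. Each surface belongs to $o(N)$ of the families, so $C(p_1,x)=C(p_2,x)$ for only $o(N^4)$ tuples. By B\'ezout's theorem, $x$ is an isolated point of the complex intersection of the three surfaces for only $O(N^3D^3)=o(N^4)$ tuples.

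Discard both kinds, and fix $p_1,p_2$ that occur in $\gtrsim N^2$ remaining tuples. For each of these tuples, $C(p,x)$ contains a component of $C(p_1,x)\cap C(p_2,x)$ through $x$. There are at most four components, and we let $\gamma(x)$ be the one that occurs most often. We keep only the pairs with $\gamma(x)\subset C(p,x)$.

This step used only that each family consists of $O(D)$ irreducible surfaces of degree at most two, and that each surface lies in $o(N)$ families. If all the surfaces are planes, it produces lines.

\emph{Step 2. The surface $C(p,x)$ is a plane for at least half of the pairs.} Suppose not, and consider the pairs for which it is a quadric cone. If $\gamma(x)$ is a line, then it contains the vertex $p$. This happens for $O(N^{5/3})$ pairs, which we discard. By Cauchy--Schwarz, there are $\gtrsim N^3/D=N^{8/3+\eps}$ triples $(p,x,y)$ with $C(p,x)=C(p,y)$. Only $O(N^{8/3})$ have $\gamma(x)=\gamma(y)$.

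Fix $x,y$ with $\gamma(x)\neq\gamma(y)$. If two distinct irreducible quadrics contain both curves, then their complete intersection is exactly $\gamma(x)\cup\gamma(y)$, by degree. So every quadric containing both curves lies in their pencil. Either at most four members of the pencil are singular, or all are. In the latter case, differentiating the determinant at a member of rank three shows that its vertex lies on every member, and hence on $\gamma(x)\cup\gamma(y)$. Thus there are $O(N^{2/3})$ choices for $p$, and $O(N^{8/3})$ triples in all. This is a contradiction.

\emph{Step 3. Planes are also impossible.} Keep the pairs for which $C(p,x)$ is a plane. Unless $\gamma(x)$ is a real line, it lies in at most one real plane, and $x$ occurs in $o(N)$ pairs. So we may assume that each $\gamma(x)$ is a real line.

By \eqref{spread}, only $O(D)$ planes through $\gamma(x)$ contain at least $B$ points of $P$. A given plane occurs in this way for $o(N)$ points $x$. We can therefore repeat Step 1 with these families, exchanging the roles of $p$ and $x$. We obtain lines $\mu(p)\ni p$, and $\gtrsim N^2$ pairs for which $C(p,x)$ contains both $\gamma(x)$ and $\mu(p)$. After discarding more pairs, we may assume that each $x$ that occurs has $\gtrsim N$ partners $p$.

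Only $o(N^3)$ triples $(p_1,p_2,p_3)$ have two equal lines $\mu(p_i)$. By H\"older's inequality, there are thus three distinct lines $\mu(p_i)$, and a set $X$ of $\gtrsim N$ occurring points, such that $\gamma(x)$ meets all three lines in $\RR\PP^3$ for each $x\in X$. The points of $X$ occur in $\gtrsim N^2$ pairs.

If the three lines are pairwise skew, then the distinct lines $\gamma(x)$ with $x\in X$ lie in a regulus and are pairwise skew. Each plane contains at most one of them. So each $p$ has $O(DN^{2/3})=o(N)$ partners in $X$, a contradiction.

Hence two of the three lines meet at a point $o\in\RR\PP^3$. Remove from $X$ the $o(N)$ points in the plane of those two lines. Every remaining $\gamma(x)$ passes through $o$. So $\gtrsim N^2$ pairs of points lie in planes through $o$ that contain at least $B$ points of $P$.

Project $P\setminus\{o\}$ from $o$. The image is a planar multiset with multiplicities at most $s=\lceil2N^{2/3}\rceil$. It splits into $s$ sets without repetition, each of size $O(N/s)$. Suppose that $n$ planes through $o$ each contain at least $k\geq B$ points. The Szemer\'edi--Trotter theorem gives
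$$nk\lesssim s\big((N/s)^{2/3}n^{2/3}+N/s+n\big),\qquad\text{so}\qquad n\lesssim sN^2k^{-3}+Nk^{-1}.$$
Summing $nk^2$ over dyadic $k$ between $B$ and $N^{1-\eps}$, we find that these planes contain only $O(N^{2-\eps})$ pairs. This contradiction proves the lemma.
\end{proof}

\subsection{Counting the triangles}

Let $P$ be as in Theorem \ref{main}. We may assume that $\eps<1/10$ and that $N$ is large. Implied constants may now depend on $\eps$.

While some curve contains at least $N^{2/3}$ remaining points, remove those points. This takes at most $N^{1/3}$ steps. If at least half of $P$ is removed, dyadic pigeonholing gives $n\leq N^{1/3}$ curves with at least $S\geq N^{2/3}$ points each, where $nS\gtrsim N/\log N$. Lemma \ref{curves} then gives $t(P)\gtrsim N^2/\log^2N$.

Otherwise, replace $P$ by the remaining set and $N$ by its size. Every curve now contains at most $2N^{2/3}$ points. If some plane contains more than $N^{1-\eps}$ points, Theorem \ref{rudnev} gives $t(P)\gtrsim N^{2-2\eps}$. We may therefore assume \eqref{spread}.

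For each $p$, build $\ZZ_p$ by repeatedly adding a cone at $p$ that contains at least $N^{2/3+\eps}$ points not yet covered. Call a pair $\{p,x\}$ \emph{good} if $x$ is not covered by $\ZZ_p$, $p$ is not covered by $\ZZ_x$, and the line $px$ contains at most $N^\eps$ points of $P$. By the Szemer\'edi--Trotter theorem and \eqref{spread}, the last condition fails for $O(N^{2-\eps}+N^{5/3})$ pairs. Together with Lemma \ref{cones}, this shows that all but $o(N^2)$ pairs are good.

The \emph{multiplicity} of a distance is the number of ordered pairs in $P$ that realize it. Give a pair the color $j$ if the multiplicity of its distance lies in $[N^{j\eps},N^{(j+1)\eps})$. There are $O(1/\eps)$ colors, so Ramsey's theorem and averaging give $\gtrsim N^3$ monochromatic triples. Only $o(N^3)$ triples are collinear or contain a pair that is not good. Hence there is a color $j$ such that the graph $H$ of good pairs of color $j$ contains $\gtrsim N^3$ non-collinear triangles. Let $t\leq t(P)$ be the number of their congruence classes.

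The edges of $H$ have at most $N^{2-j\eps}$ different lengths, so $t\leq N^{3(2-j\eps)}$. Consequently
$$\mathcal E(H)\leq N^2\cdot N^{(j+1)\eps}\leq N^{4+\eps}t^{-1/3}.$$
By construction, $H$ satisfies the hypotheses of Proposition \ref{energy}. That proposition and Cauchy--Schwarz give
$$\frac{N^6}{t}\lesssim\mathcal T(H)\lesssim N^{14/3+5\eps}\,t^{-1/3}+N^{4+4\eps}.$$
So either $t^{2/3}\gtrsim N^{4/3-5\eps}$ or $t\gtrsim N^{2-4\eps}$. In both cases $t\gtrsim N^{2-8\eps}$. As $\eps$ was arbitrary, Theorem \ref{main} follows. \qed

\section{What the argument leaves open}

We have not bounded the total number of pairs of congruent triangles in an arbitrary set. Proposition \ref{energy} concerns only good pairs, and it involves $\mathcal E(H)$. It is natural to ask whether the total is always $O_\eps(N^{4+\eps})$, and whether Theorem \ref{rich} holds without the threshold on $\kappa_g$.

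In $\RR^d$ with $d\geq4$, the grid has $O(N^{6/d})$ distinct triangles, and one may guess that this is nearly minimal. Our proof does not address this case. It relies on the fact that the rotations about a point form a three-dimensional projective space, where Theorem \ref{gk} applies.

\end{document}
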